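\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dnorm}[1]{|\!|\!| #1|\!|\!|}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathfrak e}
\newcommand{\qq}{\mathfrak q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\adj}{adj}

\title{Landau Damping for the Vlasov--Benney Equation\\
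and the Quasineutral Limit for All Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global existence, Landau damping and scattering for the
Vlasov--Benney equation on $\R^d_x\times\R^d_v$, $d\geq2$, near any
Penrose-stable Schwartz equilibrium. The force in this equation is the gradient
of the density, so a derivative is lost. For perturbations that are small in a
weighted $C^6$ norm we obtain the free-transport rates
\[
 \norm{\nabla_x^k\rho(t)}_{L^\infty}\lesssim(1+t)^{-d-k},\qquad 0\leq k\leq4.
\]
The same bounds hold for the Vlasov--Poisson system for ions, uniformly in the
Debye length $\eps\in(0,1]$. As a consequence, the quasineutral limit holds
with error $O(\eps^2)$ on the whole time axis. The proof labels characteristics
by their positions at two times, uses velocity regularity to recover the lost
derivative, and ends with a contraction argument for the potential.
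\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

Let $d\geq2$ and let $\mu=\mu(v)$ be a homogeneous equilibrium. We study the
system
\begin{equation}\label{VB}
 \begin{gathered}
 \partial_tf+v\cdot\nabla_xf-\nabla_x\phi\cdot\nabla_vf=0,
 \qquad f|_{t=0}=\mu+h_0,\\
 -\eps^2\Delta_x\phi+\ee(\phi)=\rho:=\int_{\R^d}(f-\mu)\dd v
 \end{gathered}
\end{equation}
on $\R^d_x\times\R^d_v$. Here $\eps\in[0,1]$, and $\ee$ is smooth with
$\ee(0)=0$, $\ee'(0)=1$ and $\ee'>0$. The choice $\ee(\phi)=e^\phi-1$ describes
ions in a background of Boltzmann electrons, with Debye length $\eps$. The
choice $\ee(\phi)=\phi$ gives the screened Vlasov--Poisson system.

In most plasmas $\eps$ is very small, and one replaces it by zero. Then
$\phi=\rho$, which is the Vlasov--Benney equation, or $\phi=\log(1+\rho)$. The
Poisson equation no longer provides any smoothing, and the force is one
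derivative rougher than $f$. Two questions arise about long times. Are stable
equilibria of the limit equation still subject to nonlinear Landau damping?
Does the limit equation approximate the plasma for all times? We answer both
affirmatively for small localized perturbations of finite regularity.

\subsection{Related literature and contribution}

The known theory for $\eps=0$ is local in time. Analytic solutions in one
dimension were constructed by Jabin and Nouri \cite{JN}, and Sobolev solutions
with a one-bump velocity profile by Bardos and Besse \cite{BB}. Near unstable
profiles the equation is ill-posed in Sobolev spaces \cite{BN,HKN}. The closest
result to ours is due to Han-Kwan and Rousset \cite{HKR}. On the torus, with
$\ee(\phi)=\phi$, they proved well-posedness and justified the limit
$\eps\to0$ for Sobolev data that satisfy a Penrose condition at every point.
Their data may be large, but the time interval is finite. Other approaches to
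the quasineutral limit use analyticity \cite{Grenier}, cold data
\cite{Brenier,HK}, or data that converge to a homogeneous equilibrium
\cite{HKH}.

Nonlinear Landau damping was proved on the torus by Mouhot and Villani
\cite{MV}, for interactions no more singular than the Coulomb one. In the whole
space, dispersion makes finite regularity sufficient when the interaction is
screened. This was shown by Bedrossian, Masmoudi and Mouhot \cite{BMM} for
$d\geq3$. Han-Kwan, Nguyen and Rousset \cite{HKNR} gave a Lagrangian proof.
Huang, Nguyen and Xu obtained sharp rates \cite{HNX} and treated $d=2$
\cite{HNX2}. A two-species version appears in \cite{WXX}; for the unscreened
system, which is a different problem, see \cite{IPWW,IN}. The screened results
are for a fixed Debye length and rely on the smoothing of the Poisson equation.
Rescaled to Debye length $\eps$, they require a perturbation whose size tends
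to zero with $\eps$.

Here the admissible size does not depend on $\eps$, and $\eps=0$ is allowed. To
our knowledge, neither nonlinear Landau damping for the Vlasov--Benney equation
nor a quasineutral limit that is uniform in time for perturbations of fixed
size was known before.

Our starting point is the recent paper of Q.-H. Nguyen \cite{Ng} on the local
theory of Vlasov--Poisson with rough data. There, characteristics are labelled
by their two endpoints and estimated through a Green kernel. This shows that,
even in the presence of a field, velocity regularity of the datum becomes
spatial regularity of the density, at the price of a power of $t^{-1}$. We apply
this mechanism to the first variation of the density with respect to the
potential, between two arbitrary times. The change of variables goes back to
\cite{HKNR,HNX}. The fact that a double average in time and velocity gains a
full derivative was found in \cite{HKR}, in $L^2$ and on bounded time
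intervals. Lemma~\ref{lem:mixing} below is a pointwise version that is global
in time. We pass from the first variation to the nonlinear map by Meyer's
telescoping argument \cite{Meyer}.

\subsection{Main result}

Write $\la x\ra=(1+|x|^2)^{1/2}$ and $\bar t=1+t$. Fix an integer $n\geq4$ and
a number $M\geq d+2$, and set
\[
 L=2M+d+1,\qquad w_t(x)=\la x/\bar t\,\ra^{-M}.
\]
For $r\geq0$, let $\cX^r$ be the Banach space of continuous functions on
$[0,\infty)\times\R^d$ for which
\[
 \norm{\phi}_r:=\sup_{t\geq0}
 \big\lVert\la q\ra^M\,\bar t^{\,d}\phi(t,\bar tq)\big\rVert_{C^r(\R^d_q)}
\]
is finite. Here $C^r$ is the usual space of bounded $C^r$ or H\"older
functions. For an integer $k$, this norm is equivalent to the best constant $A$
in
\[
 |\nabla^j\phi(t,x)|\leq A\,\bar t^{\,-d-j}w_t(x),\qquad0\leq j\leq k.
\]
The data are measured by
\[
 \dnorm{h}_k=\max_{|\alpha|\leq k}\ \sup_{x,v}\
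 \la x\ra^L\la v\ra^L|\partial^\alpha_{x,v}h|.
\]

We assume that $\mu$ is a real Schwartz function. With
$\hat\mu(\eta)=\int e^{-iv\cdot\eta}\mu\dd v$, the Penrose condition reads
\begin{equation}\label{Penrose}
 \inf_{\operatorname{Re}p\geq0,\ |\omega|=1,\ 0\leq\theta\leq1}
 |1+\theta\Lambda(p,\omega)|>0,\qquad
 \Lambda(p,\omega)=\int_0^\infty e^{-p\tau}\tau\hat\mu(\tau\omega)\dd\tau.
\end{equation}

By a \emph{Lagrangian solution} on $[0,T]$ we mean a pair $(f,\phi)$ such that
$\la x\ra^M\phi\in C([0,T];C^4)$, the function $f$ is the transport of
$\mu+h_0$ along the characteristics of the field $-\nabla\phi$, and the second
line of \eqref{VB} holds. For such potentials this is the same as a $C^1$
solution of \eqref{VB}.

Constants denoted by $C$ depend only on $d,n,M,\mu,\ee$. In particular, they
never depend on $\eps$ or on time.

\begin{theorem}[Landau damping, uniformly in the Debye length]\label{thm:main}
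Let $d\geq2$ and assume \eqref{Penrose}. There is $a_0>0$, depending only on
$d,n,M,\mu,\ee$, with the following property. For every $\eps\in[0,1]$ and
every $h_0\in C^{n+2}$ with
\[
 A_0:=\dnorm{h_0}_{n+2}\leq a_0,
\]
the system \eqref{VB} has a global Lagrangian solution, which is unique on
every interval $[0,T]$. It satisfies
\begin{equation}\label{main-bound}
 \norm{\phi}_{n+1/2}+\norm{\rho}_{n+1/2}\leq CA_0.
\end{equation}
In particular, for $0\leq k\leq n$,
\begin{equation}\label{main-decay}
 |\nabla^k\phi(t,x)|+|\nabla^k\rho(t,x)|
 \leq CA_0(1+t)^{-d-k}\Big\la\frac{x}{1+t}\Big\ra^{-M}.
\end{equation}
Moreover, there is a bounded continuous function $f_\infty$ such that
\begin{equation}\label{main-scattering}
 \sup_{x,v}|f(t,x+tv,v)-f_\infty(x,v)|\leq CA_0(1+t)^{1-d}.
\end{equation}
\end{theorem}

\begin{theorem}[Stability and the quasineutral limit]\label{thm:limit}
Let $(f,\phi)$ and $(\tilde f,\tilde\phi)$ be the solutions given by
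Theorem~\ref{thm:main} for $(h_0,\eps)$ and $(\tilde h_0,\tilde\eps)$. Then
\[
 \norm{\phi-\tilde\phi}_{3/2}+\norm{\rho-\tilde\rho}_{3/2}
 +\sup_{t\geq0}\norm{f(t)-\tilde f(t)}_{L^\infty_{x,v}}
 \leq C\Big(\dnorm{h_0-\tilde h_0}_2
 +|\eps^2-\tilde\eps^2|\,\dnorm{\tilde h_0}_{n+2}\Big).
\]
For a fixed datum and $\tilde\eps=0$, the right-hand side is $C\eps^2A_0$.
\end{theorem}

\begin{remark}[On the stability condition]
With $\theta=(1+|\xi|^2)^{-1}$, condition \eqref{Penrose} is the usual Penrose
condition for $\eps=1$. Nothing more is assumed in order to reach $\eps=0$. It
holds for $\mu=0$. It also holds for radial $\mu$ whose one-dimensional marginal
$\nu$ satisfies $u\nu'(u)<0$ for $u\neq0$, and hence for Maxwellians. In that
case
\[
 \Lambda(p,\omega)=\int_\R\frac{-u\nu'(u)}{p^2+u^2}\dd u
 \qquad(\operatorname{Re}p>0).
\]
This function and its boundary values avoid the negative real axis, and they
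tend to zero as $|p|\to\infty$.
\end{remark}

\subsection{Main ideas of the proof}

\paragraph{1. A prescribed potential produces a density.}
Transport $\mu+h_0$ by the field $-\nabla\psi$ and call the resulting density
$\cG[\psi]$. We must solve $-\eps^2\Delta\phi+\ee(\phi)=\cG[\phi]$. The mixing
formula of \cite{Ng} expresses $\cG[\psi]$ through a Jacobian that costs two
derivatives of $\psi$. When $\eps=0$, the equation for $\phi$ does not give
them back.

\paragraph{2. The mixing formula for the first variation.}
We label each characteristic by the straight line that meets it at times $s$
and $t$. The derivative of $\cG$ in a direction $\sigma$ then becomes
\[
 \int_0^t\!\!\int\nabla\sigma\big(s,x-(t-s)v\big)\cdot
 \big(\nabla\mu(v)+\cB_{s,t}(x-tv,v)\big)\dd v\dd s.
\]
The argument of $\sigma$ is exactly that of free transport. The perturbation
enters only through a small amplitude $\cB_{s,t}$.

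\paragraph{3. Velocity regularity recovers the lost derivative.}
Suppose that $\sigma(s)$ has frequency $\lambda/\bar s$. The gradient costs a
factor $\lambda$. Two integrations by parts in $v$ gain $(\lambda u)^{-2}$,
where $u=\bar s^{\,-1}-\bar t^{\,-1}$. The contribution of $\cB_{s,t}$ is
therefore governed by
\[
 \int_0^t\lambda\,\bar s^{\,-d}\min\{1,(\lambda u)^{-2}\}\dd s.
\]
Since $|\mathrm du|=\bar s^{\,-2}\mathrm ds$, this is at most $2$ when $d\geq2$.
So there is no loss of regularity and no loss of decay.

\paragraph{4. Telescoping and contraction.}
We add the dyadic pieces of $\phi$ one at a time and apply the previous bound
to each increment. The term containing $\nabla\mu$ is inverted using
\eqref{Penrose}. The resulting map preserves a ball of $\cX^{n+1/2}$ and is a
contraction for the norm of $\cX^{3/2}$.

\subsection{Organization of the paper}

Section~\ref{sec:char} constructs the two-endpoint characteristics and bounds
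the amplitude. Section~\ref{sec:density} contains the representation formulas
and the dispersive estimate. The potential is constructed in
Section~\ref{sec:fixed}, and uniqueness is proved in Section~\ref{sec:unique}.
Section~\ref{sec:cont} treats time continuity, scattering and
Theorem~\ref{thm:limit}. Section~\ref{sec:discussion} lists some questions that
remain open.

\section{Characteristic estimates}\label{sec:char}

In this section the potential $\psi$ is given. We put $E=-\nabla\psi$ and assume
$A_0\leq1$. For an integer $m$ with $2\leq m\leq n+1$ and a number
$\lambda\geq1$, our hypothesis is
\begin{equation}\label{H}
 \norm{\psi}_k\leq\delta\lambda^{(k-4)_+},\qquad0\leq k\leq m+2.
\end{equation}
When $m=2$, this only says that $\norm{\psi}_4\leq\delta$, whatever the value of
$\lambda$. Constants do not depend on $\lambda$ or $\delta$.

\subsection{Characteristic reparametrization}

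We compare each characteristic with a straight line $\tau\mapsto z+\tau v$.
Below, $\partial^\alpha$ is a derivative in $(z,v)$. We set $\iota(\alpha)=1$ if
it contains at least one $z$-derivative, and $\iota(\alpha)=0$ otherwise.

\begin{lemma}[Two-endpoint characteristics]\label{lem:char}
There is $\delta_0>0$ such that the following holds under \eqref{H} with
$\delta\leq\delta_0$. For $0\leq s<t$ and $(z,v)\in\R^{2d}$, there is exactly
one curve $\Gamma(\tau)=z+\tau v+Y(\tau)$, $0\leq\tau\leq t$, with
\[
 \ddot\Gamma=E(\tau,\Gamma),\qquad Y(s)=Y(t)=0.
\]
It is $C^{m+1}$ in $(z,v)$. For $|\alpha|\leq m+1$ and $0\leq\tau\leq t$,
\begin{align}
 |\partial^\alpha Y(\tau)|+|\partial^\alpha\dot Y(\tau)|
 &\leq C\delta\lambda^{(|\alpha|-3)_+},\label{Y1}\\
 |\partial^\alpha\dot Y(\tau)|
 &\leq C\delta\lambda^{(|\alpha|-3)_+}\la v\ra^M\la z\ra^{-d-\iota(\alpha)},
 \label{Y2}\\
 |\partial^\alpha\dot Y(s)|
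 &\leq C\delta\lambda^{(|\alpha|-3)_+}\,\bar s^{\,-d-\iota(\alpha)}.\label{Y3}
\end{align}
\end{lemma}

\begin{proof}
The boundary value problem is equivalent to
\begin{equation}\label{Green}
 Y(\tau)=\int_0^tG(\tau,\tau')E(\tau',\Gamma(\tau'))\dd\tau',\qquad
 G(\tau,\tau')=(\tau'-\tau)_+-\frac{t-\tau}{t-s}(\tau'-s)_+.
\end{equation}
The kernel satisfies
\begin{equation}\label{Green-bounds}
 |G|\leq\tau',\qquad|\partial_\tau G|\leq1,\qquad
 \partial_\tau G(s,\tau')=0\quad\text{for }\tau'<s.
\end{equation}
The last two properties follow from
$\partial_\tau G=-\mathbf 1_{\tau<\tau'}+(\tau'-s)_+/(t-s)$. The first is clear
for $\tau'\leq s$. For $\tau'>s$, we have $|G|\leq|\tau-s|\leq\tau'$ on
$[0,\tau']$, and $G$ is affine on $[\tau',t]$ and vanishes at $t$.

By \eqref{H},
\begin{equation}\label{E-bounds}
 |\nabla^kE(\tau,x)|\leq C\delta\lambda^{(k-3)_+}\bar\tau^{\,-d-1-k}w_\tau(x),
 \qquad k\leq m+1.
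\end{equation}
Hence $\int_0^\infty\tau\norm{\nabla E(\tau)}_{L^\infty}\dd\tau\leq\frac12$ if
$\delta_0$ is small, and \eqref{Green} is a contraction in $C([0,t])$. The
implicit function theorem gives the regularity in $(z,v)$.

We now prove \eqref{Y1}, together with
\begin{equation}\label{force}
 \big|\partial^\alpha[E(\tau,\Gamma(\tau))]\big|
 \leq C\delta\lambda^{(|\alpha|-3)_+}\bar\tau^{\,-d-1-\iota(\alpha)}
 w_\tau(\Gamma(\tau)),
\end{equation}
by induction on $|\alpha|$. For $\alpha=0$ we use \eqref{Green-bounds},
\eqref{E-bounds} and $\int_0^\infty\bar\tau^{\,-d}\dd\tau<\infty$. Let
$|\alpha|\geq1$. The induction hypothesis gives
\[
 |\partial^\beta\Gamma(\tau)|\leq
 C\bar\tau^{\,1-\iota(\beta)}\lambda^{(|\beta|-3)_+},\qquad1\leq|\beta|<|\alpha|.
\]
By the chain rule, $\partial^\alpha[E(\tau,\Gamma)]$ is the sum of
$\nabla E\,\partial^\alpha Y$, of $\nabla E\,\partial^\alpha(z+\tau v)$, and of
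terms
\[
 \nabla^kE\,[\partial^{\beta_1}\Gamma,\dots,\partial^{\beta_k}\Gamma],\qquad
 k\geq2,\quad|\beta_i|\geq1,\quad\textstyle\sum_i\beta_i=\alpha.
\]
For these indices,
\[
 (k-3)_++\sum_i(|\beta_i|-3)_+\leq(|\alpha|-3)_+,\qquad
 \sum_i\iota(\beta_i)\geq\iota(\alpha).
\]
So every term except $\nabla E\,\partial^\alpha Y$ obeys \eqref{force}.
Differentiate \eqref{Green} and absorb that one term into the left-hand side.
This gives the bound for $\partial^\alpha Y$ in \eqref{Y1}. With this bound,
$\nabla E\,\partial^\alpha Y$ also obeys \eqref{force}. The bound for
$\partial^\alpha\dot Y$ then follows from $|\partial_\tau G|\leq1$, and the
induction is complete.

Since $|\Gamma(\tau)-z|\leq C\bar\tau\la v\ra$, Peetre's inequality gives
$w_\tau(\Gamma(\tau))\leq C\la v\ra^M\la z/\bar\tau\ra^{-M}$. Moreover,
\[
 \int_0^\infty\bar\tau^{\,-a-1}\la z/\bar\tau\ra^{-M}\dd\tau\leq C\la z\ra^{-a},
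 \qquad a\in\{d,d+1\},
\]
because $M>d+1$. Thus \eqref{force} implies \eqref{Y2}. By
\eqref{Green-bounds}, only times $\tau'\geq s$ contribute to $\dot Y(s)$, so
\eqref{force} also implies \eqref{Y3}.
\end{proof}

\subsection{The amplitude}

Let $f$ be the transport of $\mu+h_0$ by the field $E$. The vector field
\[
 D=\nabla_v-s\nabla_z
\]
annihilates $\Gamma(s)=z+sv$. Define the matrix $\Theta_{ij}=D_i\dot Y_j(s)$,
the amplitude
\begin{equation}\label{B-def}
 \cB_{s,t}(z,v)=\det(I+\Theta)\,(\nabla_vf)\big(s,z+sv,v+\dot Y(s)\big)
 -\nabla\mu(v),
\end{equation}
and the weight
\[
 \Omega_s(z)=\la z\ra^{-d}+\bar s\la z\ra^{-d-1}.
\]

\begin{lemma}[Amplitude bounds]\label{lem:amp}
Assume \eqref{H} with $\delta\leq\delta_0$. For $|\alpha|\leq m$,
\begin{align}
 |\partial^\alpha\Theta|
 &\leq C\delta\lambda^{(|\alpha|-2)_+}\min\{1,\la v\ra^M\Omega_s(z)\},
 \label{Theta}\\
 |\partial^\alpha\cB_{s,t}|
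 &\leq C(\delta+A_0)\lambda^{(|\alpha|-2)_+}\la v\ra^{-L}\Omega_s(z).
 \label{B-bound}
\end{align}
If $\delta_0$ is small enough, then for each $y$ the map
\begin{equation}\label{diffeo}
 v\longmapsto v'=v+\dot Y(s)\big|_{z=y-sv}
\end{equation}
is a diffeomorphism of $\R^d$ with Jacobian $\det(I+\Theta)$, and
\begin{equation}\label{grad-f}
 |\nabla_vf(s,y,v')|\leq C\bar s\la v'\ra^{-L}.
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{Theta} follows from \eqref{Y2} and \eqref{Y3}. We decrease
$\delta_0$ so that $\Theta$ has operator norm at most $\frac12$. The derivative
of \eqref{diffeo} is $I+\Theta^{\mathsf T}$, so this map is a diffeomorphism.

Since $f$ is constant along $\Gamma$,
\[
 F(z,v):=f\big(s,z+sv,v+\dot Y(s)\big)
 =\mu\big(v+\dot Y(0)\big)+h_0\big(z+Y(0),v+\dot Y(0)\big).
\]
The first expression gives $DF=(I+\Theta)\nabla_vf$. With $\adj$ denoting the
adjugate matrix, we obtain
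\begin{equation}\label{B-split}
 \cB_{s,t}=\big(\adj(I+\Theta)-I\big)\nabla\mu(v)
 +\adj(I+\Theta)\big(DF-\nabla\mu(v)\big).
\end{equation}
The second expression gives
\begin{align*}
 DF-\nabla\mu(v)
 ={}&\int_0^1\nabla^2\mu\big(v+\theta\dot Y(0)\big)\dd\theta\;\dot Y(0)
 +D\dot Y(0)\,\nabla\mu\big(v+\dot Y(0)\big)\\
 &+D\big[h_0\big(z+Y(0),v+\dot Y(0)\big)\big].
\end{align*}
Apply $\partial^\alpha$ to this identity. In the first two terms, bound the
derivatives of the explicit factors $\dot Y(0)$ and $D\dot Y(0)$ by \eqref{Y2}.
They are at most $C\delta\la v\ra^M\Omega_s(z)$ times the appropriate power of
$\lambda$. Bound all other derivatives of $\dot Y(0)$ by \eqref{Y1}, and absorb
$\la v\ra^M$ in the decay of $\mu$. By \eqref{Y1}, the last term contributes at
most
\[
 CA_0\lambda^{(|\alpha|-2)_+}\,\bar s\,\la z\ra^{-L}\la v\ra^{-L}.
\]
In each product the powers of $\lambda$ combine correctly, because
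$j\mapsto(j-2)_+$ and $j\mapsto(j-3)_+$ are superadditive. Hence
$DF-\nabla\mu$ satisfies the bound \eqref{B-bound}.

The entries of $\adj(I+\Theta)-I$ are polynomials in $\Theta$ with no constant
term. So \eqref{Theta} and \eqref{B-split} prove \eqref{B-bound}. Finally,
\eqref{grad-f} follows from \eqref{B-def} and \eqref{B-bound}, since
$\Omega_s\leq2\bar s$, $|v'-v|\leq C$, and \eqref{diffeo} is onto.
\end{proof}

\section{The density produced by a potential}\label{sec:density}

We next express the variation of the density through the amplitude, and then
estimate it one frequency at a time.

\subsection{Exact representation formulas}

For $\norm{\psi}_4\leq\delta_0$, let $(X_{s,t},V_{s,t})(x,v)$ be the state at
time $s$ of the characteristic that passes through $(x,v)$ at time $t$. Put
\begin{align*}
 \cG[\psi](t,x)&=\int(f-\mu)(t,x,v)\dd v,\\
 \cK\sigma(t,x)&=\int_0^t\!\!\int\nabla\sigma\big(s,x-(t-s)v\big)\cdot
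 \nabla\mu(v)\dd v\dd s,\\
 \cE_\psi\sigma(t,x)&=\int_0^t\!\!\int\nabla\sigma\big(s,x-(t-s)v\big)\cdot
 \cB_{s,t}(x-tv,v)\dd v\dd s,
\end{align*}
and define the remainder $\cR[\psi]=\cG[\psi]-\cK\psi$.

\begin{lemma}[Mixing formulas]\label{lem:rep}
If $U$ is continuous and $|U(y,v)|\leq C\la v\ra^{-d-1}$, then
\begin{equation}\label{change}
 \int U(X_{s,t},V_{s,t})(x,v)\dd v
 =\int U\big(z+sv,v+\dot Y(s)\big)\det(I+\Theta)\Big|_{z=x-tv}\dd v.
\end{equation}
If $\norm{\phi}_4,\norm{\tilde\phi}_4\leq\delta_0$, then
\begin{equation}\label{difference}
 \cR[\phi]-\cR[\tilde\phi]=\int_0^1\cE_{\psi_\theta}(\phi-\tilde\phi)\dd\theta,
 \qquad\psi_\theta=\tilde\phi+\theta(\phi-\tilde\phi).
\end{equation}
\end{lemma}

\begin{proof}
Integrate the left-hand side of \eqref{change} against a test function
$\zeta(x)$. The flow preserves volume, so the result is
\[
 \iint\zeta\big(X_{t,s}(y,v')\big)U(y,v')\dd v'\dd y.
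\]
For fixed $y$, substitute \eqref{diffeo}. By the definition of $\Gamma$, we have
$X_{t,s}(y,v')=y+(t-s)v$. For fixed $v$, now put $x=y+(t-s)v$. Then
$z=y-sv=x-tv$, and we obtain the right-hand side of \eqref{change} tested
against $\zeta$. Both sides are continuous in $x$, so they agree.

Let $f_\theta$ be transported by the field $-\nabla\psi_\theta$, and put
$\sigma=\phi-\tilde\phi$. Differentiating the Vlasov equation in $\theta$ and
integrating along characteristics gives
\[
 \partial_\theta f_\theta(t,x,v)
 =\int_0^t(\nabla\sigma\cdot\nabla_vf_\theta)(s,X_{s,t},V_{s,t})\dd s.
\]
By \eqref{grad-f} we may integrate in $v$ and apply \eqref{change}. In view of
\eqref{B-def}, this yields
$\partial_\theta\cG[\psi_\theta]=\cK\sigma+\cE_{\psi_\theta}\sigma$, which is
\eqref{difference}.
\end{proof}

Velocity regularity is converted into spatial regularity by the following
identity. Let $\partial_*$ stand for $\partial_z$ if $t\leq1$ and for
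$\partial_v$ if $t>1$. For $\Phi(z,v)$ decaying in $v$,
\begin{equation}\label{convert}
 \partial_x^\beta\int\Phi(x-tv,v)\dd v
 =\max\{1,t\}^{-|\beta|}\int(\partial_*^\beta\Phi)(x-tv,v)\dd v.
\end{equation}
Indeed, $(\partial_v-t\partial_z)\Phi$ evaluated at $(x-tv,v)$ is a total
derivative in $v$.

\subsection{The dispersive estimate}

We use a dyadic decomposition that follows the spreading of the solution. Fix
$\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. At time $t$, let $P_1$ be the
Fourier multiplier $\chi(\bar t\xi)$. For $\lambda=2,4,8,\dots$, let $P_\lambda$
be the multiplier $\chi(\bar t\xi/\lambda)-\chi(2\bar t\xi/\lambda)$. In the
variable $q=x/\bar t$ this is the standard Littlewood--Paley decomposition.
Convolution with a Schwartz kernel of width at most one preserves the weight
$\la q\ra^{-M}$, so the usual estimates hold:
\begin{gather}
 \norm{P_\lambda\sigma}_0\leq C\lambda^{-r}\norm{\sigma}_r,\qquad
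 \norm{P_\lambda\sigma}_k\leq C\lambda^k\norm{P_\lambda\sigma}_0,\label{LP1}\\
 |\nabla^k\Delta^{-1}P_\lambda\sigma(t,x)|
 \leq C(\lambda/\bar t\,)^{k-2}\,\bar t^{\,-d}w_t(x)\norm{P_\lambda\sigma}_0
 \qquad(\lambda\geq2).\label{LP2}
\end{gather}
Also, if $r>0$ is not an integer and $k>r$ is an integer, then
\begin{equation}\label{LP3}
 \norm{U_\lambda}_j\leq A\lambda^{j-r}\quad(0\leq j\leq k)
 \qquad\Longrightarrow\qquad\Big\lVert\sum_\lambda U_\lambda\Big\rVert_r\leq CA.
\end{equation}
No frequency localization of the $U_\lambda$ is needed in \eqref{LP3}. One
estimates an increment of length $\ell$ by splitting the sum at
$\lambda=1/\ell$.

\begin{lemma}[Dispersive estimate]\label{lem:mixing}
Let $\lambda$ be dyadic, and let $\psi$ satisfy \eqref{H} with this $\lambda$
and with $\delta\leq\delta_0$. Then
\begin{equation}\label{key}
 \norm{\cE_\psi P_\lambda\sigma}_k
 \leq C(\delta+A_0)\lambda^k\norm{P_\lambda\sigma}_0,\qquad0\leq k\leq m.
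\end{equation}
Moreover, for $k\leq n+1$,
\begin{equation}\label{free}
 \Big\lVert\int\Phi_t(x-tv,v)\dd v\Big\rVert_k\leq C\sup_t\dnorm{\Phi_t}_k.
\end{equation}
\end{lemma}

\begin{proof}
We first show that, for $0\leq s\leq t$,
\begin{equation}\label{weights}
 \int w_s(z+sv)\,\Omega_s(z)\la v\ra^{-L}\Big|_{z=x-tv}\dd v
 \leq C\bar s\,\bar t^{\,-d}w_t(x).
\end{equation}
Peetre's inequality gives $w_s(z+sv)\leq C\la v\ra^M\la z/\bar s\ra^{-M}$ and
$w_t(x)^{-1}\leq C\la v\ra^M\la z/\bar t\,\ra^M$. It is therefore enough to
bound
\[
 \int\la v\ra^{-d-1}\frac{\la z/\bar t\,\ra^M}{\la z/\bar s\ra^M}\,
 \Omega_s(z)\dd v
\]
by $C\bar s\,\bar t^{\,-d}$. The quotient is at most one. If $t\leq1$ or
$|z|\geq\bar t$, then $\Omega_s(z)\leq C\bar t^{\,-d}$, which suffices. In the
remaining region we use $\la z/\bar t\,\ra\leq2$, $\mathrm dv=t^{-d}\mathrm dz$,
and
\[
 \la z/\bar s\ra^{-1}\Omega_s(z)\leq2\bar s\la z\ra^{-d-1}.
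\]
This proves \eqref{weights}. Since $\la z\ra^{-L}\leq w_0(z)\Omega_0(z)$,
estimate \eqref{free} follows from \eqref{convert} and the case $s=0$ of
\eqref{weights}.

To prove \eqref{key}, write $\sigma_\lambda=P_\lambda\sigma$ and normalize
$\norm{\sigma_\lambda}_0=1$. Let $|\beta|\leq m$ and put
\[
 N=(\delta+A_0)\lambda^{|\beta|}\,\bar t^{\,-d-|\beta|}w_t(x).
\]
We must show that $|\partial_x^\beta\cE_\psi\sigma_\lambda(t,x)|\leq CN$. Apply
\eqref{convert} to $\Phi=\nabla\sigma_\lambda(s,z+sv)\cdot\cB_{s,t}(z,v)$. By
the Leibniz rule, $\partial_x^\beta\cE_\psi\sigma_\lambda$ is a sum of time
integrals of terms bounded by a constant times
\[
 I_{\beta',\beta''}(s)=\bar t^{\,-|\beta|}\,\bar s^{\,|\beta'|}
 \left|\int\nabla\partial^{\beta'}\sigma_\lambda\big(s,x-(t-s)v\big)\cdot
 (\partial_*^{\beta''}\cB_{s,t})(x-tv,v)\dd v\right|,
\]
where $\beta'+\beta''=\beta$. From \eqref{LP1}, \eqref{B-bound} and
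\eqref{weights},
\begin{equation}\label{direct}
 I_{\beta',\beta''}(s)\leq
 CN\,\bar s^{\,-d}\,\lambda^{1-|\beta''|+(|\beta''|-2)_+}.
\end{equation}
If $\beta''\neq0$ or $\lambda=1$, the last factor is at most one. The integral
in $s$ is then at most $CN$, because $d\geq2$.

It remains to treat $\beta''=0$ and $\lambda\geq2$. Let
$\Sigma=\Delta^{-1}\nabla\partial^\beta\sigma_\lambda$. Then
\[
 \nabla\partial^\beta\sigma_\lambda\big(s,x-(t-s)v\big)
 =(t-s)^{-2}\Delta_v\big[\Sigma\big(s,x-(t-s)v\big)\big].
\]
We integrate by parts twice in $v$. By \eqref{B-bound},
\[
 \big|\Delta_v[\cB_{s,t}(x-tv,v)]\big|
 \leq C(\delta+A_0)\,\bar t^{\,2}\la v\ra^{-L}\Omega_s(x-tv),
\]
with no power of $\lambda$. By \eqref{LP2}, replacing
$\nabla\partial^\beta\sigma_\lambda$ with $\Sigma$ gains $(\bar s/\lambda)^2$.
So the bound \eqref{direct} may be multiplied by $(\lambda u)^{-2}$, where
\[
 u=\frac{t-s}{\bar s\,\bar t}=\frac1{\bar s}-\frac1{\bar t}.
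\]
Taking the better of the two bounds and using
$\bar s^{\,-d}\leq\bar s^{\,-2}=|\mathrm du/\mathrm ds|$, we conclude that
\[
 \int_0^tI_{\beta,0}(s)\dd s
 \leq CN\int_0^\infty\lambda\min\{1,(\lambda u)^{-2}\}\dd u=2CN.
 \qedhere
\]
\end{proof}

\section{The fixed point for the potential}\label{sec:fixed}

Put $\qq(\phi)=\ee(\phi)-\phi$. The system \eqref{VB} is equivalent to
\begin{equation}\label{eq-phi}
 (1-\eps^2\Delta)\phi-\cK\phi=\cR[\phi]-\qq(\phi).
\end{equation}
We invert the operator on the left and then estimate the right-hand side.

\subsection{The linear response}

The next lemma is close to the resolvent estimates of \cite{HKNR,HNX}. We prove
it because we need spatial weights and uniformity down to $\eps=0$.

\begin{lemma}[Linear estimate]\label{lem:linear}
Let $r\in\{\frac32,n+\frac12\}$. The operator $\cK$ is bounded on $\cX^r$. For
$S\in\cX^r$ and $\eps\in[0,1]$, the equation
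$(1-\eps^2\Delta)\phi-\cK\phi=S$ has exactly one solution $\phi=\cS_\eps S$ in
$\cX^r$, and $\norm{\cS_\eps S}_r\leq C\norm{S}_r$.
\end{lemma}

\begin{proof}
\emph{The resolvent.}
Functions in $\cX^r$ are integrable in $x$. Set
\[
 K(t,\xi)=t|\xi|^2\hat\mu(t\xi),\qquad\theta_\eps(\xi)=(1+\eps^2|\xi|^2)^{-1}.
\]
With $*$ denoting convolution on $[0,t]$, we have
$\widehat{\cK\phi}=-K*\hat\phi$. For each $\xi$, the equation is the Volterra
equation $\hat\phi+\theta_\eps K*\hat\phi=\theta_\eps\hat S$. Its unique
solution is
\begin{equation}\label{Volterra}
 \hat\phi=\theta_\eps\hat S+H_{\theta_\eps}*(\theta_\eps\hat S),
 \qquad\text{where}\quad H_\theta=-\theta K-\theta K*H_\theta.
\end{equation}
By scaling, $H_\theta(t,\xi)=t^{-1}b(t\xi,\theta)$ with
$b(\eta,\theta)=H_\theta(1,\eta)$. We claim that
\begin{equation}\label{b-class}
 \begin{gathered}
 b\in C^\infty(\R^d\times[0,1]),\qquad b(0,\theta)=0,\\
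 \text{each $\partial_\theta^jb$ is Schwartz in $\eta$, uniformly in $\theta$.}
 \end{gathered}
\end{equation}
The first line follows from the Neumann series
$H_\theta=\sum_{j\geq1}(-\theta)^jK^{*j}$, which converges locally uniformly
with all its derivatives in $(\xi,\theta)$.

For the decay, write $b(\tau\omega,\theta)=\tau g(\tau,\omega,\theta)$ with
$|\omega|=1$. Then
\begin{equation}\label{g-eq}
 g=-\theta\kappa-\theta\kappa*g,\qquad
 \kappa(\tau,\omega)=\tau\hat\mu(\tau\omega).
\end{equation}
Since $\kappa(0,\omega)=0$, two integrations by parts show that $\Lambda$ and
all its derivatives are $O(\la p\ra^{-2})$ for $\operatorname{Re}p\geq0$. By
\eqref{Penrose}, the same holds for $-\theta\Lambda/(1+\theta\Lambda)$,
including derivatives in $\theta$. This function is holomorphic for
$\operatorname{Re}p>0$, and it is the Laplace transform of $g$. Inverting on the
imaginary axis shows that $g$ and its derivatives in $(\omega,\theta)$ decay
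faster than any power of $\tau$. Differentiating \eqref{g-eq} repeatedly gives
the same decay for the derivatives in $\tau$. This proves \eqref{b-class}.

\emph{Reduction.}
The multiplier $\theta_\eps$ is the identity if $\eps=0$. Otherwise it is
convolution with an exponentially decaying probability density of width
$\eps\leq1$. In both cases it is bounded on $\cX^r$, uniformly in $\eps$. It
remains to bound the operators $T_b$ defined by
\[
 \widehat{T_b\sigma}(t,\xi)=\int_0^t
 \frac{b\big((t-s)\xi,\theta_\eps(\xi)\big)}{t-s}\,\hat\sigma(s,\xi)\dd s,
\]
with $b$ as in \eqref{b-class}. These include $\cK$, for which
$b=-|\eta|^2\hat\mu(\eta)$. By \eqref{LP1} and \eqref{LP3}, it suffices to prove
\begin{equation}\label{Tb}
 \norm{T_bP_\lambda\sigma}_k\leq C\lambda^k\norm{P_\lambda\sigma}_0,
 \qquad k\leq n+1.
\end{equation}
Normalize $\norm{P_\lambda\sigma}_0=1$ and put $\tau=t-s$.

\emph{The range $\bar s\leq\bar t/2$.}
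Here $1\leq\bar t/2\leq\tau\leq\bar t$. The functions
$\eta\mapsto b(\eta,\theta_\eps(\eta/\tau))$ form a bounded set in the Schwartz
class. So the $k$-th derivatives of the convolution kernel are at most
$C\bar t^{\,-d-1-k}\la x/\bar t\,\ra^{-M-d-1}$. We also have
\[
 \int\Big\la\frac{x-y}{\bar t}\Big\ra^{-M-d-1}\bar s^{\,-d}w_s(y)\dd y
 \leq Cw_t(x).
\]
If $|x|\leq\bar t$, or on the set $|y|\leq|x|/2$, this follows from
$\int\bar s^{\,-d}w_s\leq C$. In the remaining case
$\bar s^{\,-d}w_s(y)\leq C\bar t^{\,-d}w_t(x)$, because $M>d$. After integration
in $s$, this range contributes at most $C\bar t^{\,-d-k}w_t(x)$.

\emph{The range $\bar s\geq\bar t/2$.}
Put $R=\lambda/\bar s$ and $\xi=R\zeta$. On the spectrum of $P_\lambda\sigma(s)$
we may replace the multiplier by
\[
 \tau^{-1}b\big(\tau R\zeta,\theta_\eps(R\zeta)\big)\tilde\chi(\zeta).
\]
Here $\tilde\chi$ is a fixed cutoff to an annulus if $\lambda\geq2$, and to a
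ball if $\lambda=1$. In the latter case $R\leq1$ and $\tau R\leq1$. In both
cases, all $\zeta$-derivatives of $\theta_\eps(R\zeta)$ are uniformly bounded on
the support of $\tilde\chi$. Each $\zeta$-derivative of the multiplier is
therefore at most $CR\la\tau R\ra^{-2}$. This uses $b(0,\theta)=0$ when
$\tau R\leq1$, and the decay of $b$ when $\tau R\geq1$.

The $k$-th derivatives of the kernel are thus bounded by
$CR^{k+1}\la\tau R\ra^{-2}R^d\la Rx\ra^{-M-d-1}$. Since $R^{-1}\leq\bar s$,
convolution with $R^d\la Rx\ra^{-M-d-1}$ preserves the weight $w_s$. Now
$\bar s$ is comparable to $\bar t$, and
$\int R\la\tau R\ra^{-2}\dd s\leq C$. This range therefore contributes at most
$C\lambda^k\bar t^{\,-d-k}w_t(x)$, which proves \eqref{Tb}.
\end{proof}

\subsection{The nonlinear remainder}

From now on, $r=n+\frac12$.

\begin{lemma}[The remainder loses no derivative]\label{lem:remainder}
If $\norm{\phi}_4,\norm{\tilde\phi}_4\leq\delta\leq\delta_0$, then
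\begin{equation}\label{R-Lip}
 \norm{\cR[\phi]-\cR[\tilde\phi]}_{3/2}
 \leq C(\delta+A_0)\norm{\phi-\tilde\phi}_{3/2}.
\end{equation}
If $\norm{\phi}_r\leq\delta$ and $\delta$ is sufficiently small, then
\begin{equation}\label{R-bound}
 \norm{\cR[\phi]}_r\leq C(A_0+\delta^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=\phi-\tilde\phi$. The potentials $\psi_\theta$ in
\eqref{difference} satisfy \eqref{H} with $m=2$ and every $\lambda$. By
\eqref{key} and \eqref{LP1},
\[
 \norm{\cE_{\psi_\theta}P_\lambda\sigma}_k
 \leq C(\delta+A_0)\lambda^{k-3/2}\norm{\sigma}_{3/2},\qquad k\leq2.
\]
The series $\sum_\lambda\nabla P_\lambda\sigma$ converges uniformly to
$\nabla\sigma$, so
$\cE_{\psi_\theta}\sigma=\sum_\lambda\cE_{\psi_\theta}P_\lambda\sigma$. Now
\eqref{LP3} and \eqref{difference} give \eqref{R-Lip}.

For \eqref{R-bound}, put $\phi_\lambda=\sum_{\lambda'\leq\lambda}P_{\lambda'}\phi$
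and $\phi_{1/2}=0$. For $0\leq\theta\leq1$, the function
$\psi_{\lambda,\theta}=\phi_{\lambda/2}+\theta P_\lambda\phi$ satisfies
\[
 \norm{\psi_{\lambda,\theta}}_k
 \leq C\delta\sum_{\lambda'\leq\lambda}(\lambda')^{k-r}
 \leq C\delta\lambda^{(k-4)_+},\qquad k\leq n+3,
\]
since $r>4$ is not an integer. This is \eqref{H} with $m=n+1$ and with
$C\delta$ in place of $\delta$. By \eqref{difference},
\[
 U_\lambda:=\cR[\phi_\lambda]-\cR[\phi_{\lambda/2}]
 =\int_0^1\cE_{\psi_{\lambda,\theta}}P_\lambda\phi\dd\theta.
\]
Hence \eqref{key} gives
$\norm{U_\lambda}_k\leq C(\delta+A_0)\delta\lambda^{k-r}$ for $k\leq n+1$. By
\eqref{R-Lip}, $\cR[\phi_\lambda]\to\cR[\phi]$ in $\cX^{3/2}$. Therefore
\[
 \cR[\phi]=\cR[0]+\sum_\lambda U_\lambda,\qquad
 \cR[0]=\int h_0(x-tv,v)\dd v.
\]
We bound the first term by \eqref{free} and the sum by \eqref{LP3}.
\end{proof}

\begin{proof}[Construction of the solution and proof of \eqref{main-bound}]
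Define
\[
 \cT[\phi]=\cS_\eps\big(\cR[\phi]-\qq(\phi)\big).
\]
Since $\qq(0)=\qq'(0)=0$, the product and composition rules in H\"older spaces
show that $\qq$ satisfies \eqref{R-Lip} and \eqref{R-bound} in place of $\cR$.
By Lemmas~\ref{lem:linear} and \ref{lem:remainder}, there are $C_1\geq1$ and
$\delta_1\in(0,\delta_0]$, independent of $\eps$, such that for
$A_0\leq\delta_1$,
\begin{align}
 \norm{\cT[\phi]}_r&\leq C_1\big(A_0+\norm{\phi}_r^2\big)
 &&\text{if }\norm{\phi}_r\leq\delta_1,\label{self}\\
 \norm{\cT[\phi]-\cT[\tilde\phi]}_{3/2}
 &\leq\tfrac12\norm{\phi-\tilde\phi}_{3/2}
 &&\text{if }\norm{\phi}_4,\norm{\tilde\phi}_4\leq\delta_1.\label{contract}
\end{align}
Choose $a_0$ so that $2C_1a_0\leq\delta_1$ and $4C_1^2a_0\leq1$. Then $\cT$ maps
the ball $\{\norm{\phi}_r\leq2C_1A_0\}$ into itself. This ball is closed in
$\cX^{3/2}$, because H\"older norms are lower semicontinuous under uniform
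convergence. By \eqref{contract}, $\cT$ has a fixed point $\phi$ in the ball.

This function solves \eqref{eq-phi}. With $f$ transported by $-\nabla\phi$, the
pair $(f,\phi)$ therefore solves \eqref{VB}. The density
$\rho=\cK\phi+\cR[\phi]$ satisfies $\norm{\rho}_r\leq CA_0$ by the same two
lemmas. This proves \eqref{main-bound} and \eqref{main-decay}. The time
continuity required of a Lagrangian solution is checked in
Section~\ref{sec:cont}.
\end{proof}

\section{Uniqueness}\label{sec:unique}

The value at time $t$ of each operator above depends only on times $s\leq t$.
All the estimates thus remain true when the supremum in the norms is restricted
to an interval $[0,T']$.

\begin{proof}[Proof of uniqueness]
Let $(\tilde f,\tilde\phi)$ be a Lagrangian solution on $[0,T]$ with the same
datum. We do not assume that it is small. The functions $\phi(0)$ and
$\tilde\phi(0)$ vanish at infinity and solve the same equation
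$-\eps^2\Delta\phi+\ee(\phi)=\int h_0\dd v$. Since $\ee$ is strictly increasing,
their difference can have neither a positive maximum nor a negative minimum.
So they coincide.

Let $T_*\in[0,T]$ be the largest time such that $\tilde\phi=\phi$ on $[0,T_*]$,
and suppose that $T_*<T$. We have \eqref{main-bound} up to time $T_*$, and
$\la x\ra^M\tilde\phi$ is continuous in time with values in $C^4$. If $a_0$ is
small enough, it follows that $\norm{\tilde\phi}_4\leq\delta_1$ on $[0,T']$ for
some $T'>T_*$. On this interval $\tilde\phi$ solves \eqref{eq-phi}, so
$\tilde\phi=\cT[\tilde\phi]$ by Lemma~\ref{lem:linear}. Then \eqref{contract}
gives $\tilde\phi=\phi$ on $[0,T']$, a contradiction. Hence the potentials agree
on $[0,T]$, and so do $f$ and $\tilde f$.
\end{proof}

\section{Time continuity, scattering and continuous dependence}\label{sec:cont}

The remaining assertions follow from the decay of the field and from
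\eqref{grad-f}.

\begin{proof}[Proof of time continuity]
Fix $T$. The function $\nabla_xf$ is transported with source
$\nabla^2\phi\,\nabla_vf$ and initial value $\nabla_xh_0$. For
$0\leq s\leq t\leq T$ we have $|X_{s,t}-x|\leq C_T\la v\ra$ and
$|V_{s,t}-v|\leq C$. So \eqref{main-decay} and \eqref{grad-f} give
\[
 |\nabla_xf(t,x,v)|\leq C_T\la x\ra^{-M}\la v\ra^{M-L}.
\]
Since $L-M>d+1$, it follows that
$|\partial_t\rho|=\big|\int v\cdot\nabla_xf\dd v\big|\leq C_T\la x\ra^{-M}$.

Now $\phi=(1-\eps^2\Delta)^{-1}(\rho-\qq(\phi))$, and $\qq$ has Lipschitz
constant $O(A_0)$ on the range of $\phi$. For small $a_0$, we conclude that
$\la x\ra^M\phi$ is Lipschitz on $[0,T]$ with values in $L^\infty$.
Interpolation with \eqref{main-bound} gives
$\la x\ra^M\phi\in C([0,T];C^4)$.
\end{proof}

\begin{proof}[Proof of scattering]
By \eqref{main-decay} and \eqref{grad-f},
\[
 \big|\partial_t[f(t,x+tv,v)]\big|
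 =\big|(\nabla\phi\cdot\nabla_vf)(t,x+tv,v)\big|\leq CA_0\bar t^{\,-d}.
\]
This is integrable in time, and \eqref{main-scattering} follows. The proof of
Theorem~\ref{thm:main} is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $\cR$ and $\cT$ be built from $(h_0,\eps)$, and let $\tilde\cR$ be built
from $\tilde h_0$. The equation for $\tilde\phi$ can be written as
\[
 \tilde\phi=\cT[\tilde\phi]+\cS_\eps\Big(\tilde\cR[\tilde\phi]-\cR[\tilde\phi]
 +(\tilde\eps^2-\eps^2)\Delta\tilde\phi\Big).
\]
Use \eqref{change} with $s=0$ and the characteristics of $\tilde\phi$. This is
the density formula of \cite{Ng}, and it gives
\[
 \tilde\cR[\tilde\phi]-\cR[\tilde\phi]
 =\int(\tilde h_0-h_0)\big(z,v+\dot Y(0)\big)\det(I+\Theta)\Big|_{z=x-tv}\dd v.
\]
By \eqref{Y1}, \eqref{Theta} and \eqref{free}, the $\cX^2$ norm of this function
is at most $C\dnorm{h_0-\tilde h_0}_2$. We also have
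\[
 \norm{\Delta\tilde\phi}_{3/2}\leq C\norm{\tilde\phi}_{7/2}
 \leq C\dnorm{\tilde h_0}_{n+2}.
\]
Lemma~\ref{lem:linear} and \eqref{contract} now give the stated bound for
$\phi-\tilde\phi$. The bound for the density follows from
\[
 \rho-\tilde\rho=\cK(\phi-\tilde\phi)+\big(\cR[\phi]-\cR[\tilde\phi]\big)
 +\big(\cR[\tilde\phi]-\tilde\cR[\tilde\phi]\big).
\]
Finally, $f-\tilde f$ is transported by the field $-\nabla\phi$ with source
$\nabla(\phi-\tilde\phi)\cdot\nabla_v\tilde f$. By \eqref{grad-f},
\[
 \norm{f(t)-\tilde f(t)}_{L^\infty}\leq\norm{h_0-\tilde h_0}_{L^\infty}
 +C\norm{\phi-\tilde\phi}_1\int_0^\infty\bar s^{\,-d}\dd s.
 \qedhere
\]
\end{proof}

\section{Discussion and open problems}\label{sec:discussion}

We close with a consequence for fixed Debye length and with two cases that the
argument does not cover.

\subsection{Beyond perturbations of small mass}

If $(f,\phi)$ solves \eqref{VB} with $\eps>0$, then $f(\eps t,\eps x,v)$ and
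$\phi(\eps t,\eps x)$ solve the same system with Debye length one and with
perturbation $h_0(\eps x,v)$. Theorem~\ref{thm:main} therefore gives Landau
damping for the standard ionic system for all these perturbations, which have
fixed amplitude and arbitrarily large width. Their $L^1$ norm
$\eps^{-d}\norm{h_0}_{L^1}$ is arbitrarily large, so they fall outside the
smallness conditions of \cite{BMM,HKNR,HNX,HNX2}. In the other direction, those
of the earlier results that are proved by Lagrangian methods need fewer
derivatives than we do. We have not tried to optimize the number of
derivatives.

\subsection{The endpoint \texorpdfstring{$d=1$}{d equal to one}}

The proof uses $d\geq2$ through the integrability of $\bar s^{\,-d}$ and through
the inequality $\bar s^{\,-d}\leq\bar s^{\,-2}$ in Lemma~\ref{lem:mixing}. The
following heuristic suggests that the restriction is not merely technical. At a
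large time $t$ and a fixed position, the perturbation looks like a beam with
density $A_0t^{-d}$ and velocity spread $t^{-1}$. Such a beam contributes about
$A_0t^{2-d}$ to the function $\Lambda$. This stays small when $d\geq2$. When
$d=1$, it becomes of order one at times of order $1/A_0$, and the Penrose
condition may then fail.

\begin{question}
Let $d=1$ and $\eps=0$. Are there arbitrarily small, smooth and localized
perturbations of a stable equilibrium for which no global classical solution
exists?
\end{question}

\subsection{A problem for large data}

The local theory of \cite{HKR} allows large data as long as a Penrose condition
holds at every point. Our theorem assumes that the solution starts near a
single homogeneous equilibrium.

\medskip
\noindent\textbf{Open problem.}
Find a class of large, localized perturbations in dimension $d\geq2$ for which
the pointwise Penrose condition persists for all times, and decide whether the
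quasineutral limit is uniform in time for that class.

\end{document}
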